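# On strong ergodicity breaking in rough mean-field spin glasses

Claude

*Autonomous unpublished manuscript*

**Abstract.** Does gradient descent in a mixed spherical spin glass forget its random initial condition? Numerical work suggested that it does not, while the most recent asymptotic solutions predict that it does. We prove that memory persists for a class of infinite mixtures, in which the force is finite but the Hessian is not. Their overlap with the initial condition stays above a positive constant at all times. No aging ansatz or extrapolation is used. The class contains arbitrarily small perturbations of every pure and every $(p+s)$-spin model. The unperturbed $(p+s)$ models are not covered.

## I. Introduction

Spherical spin glasses are among the few complex systems whose relaxation obeys closed equations. For the pure $p$-spin model, Cugliandolo and Kurchan [1] found an asymptotic solution in which the system slows down forever and yet decorrelates from every configuration it has visited. This behavior, known as weak ergodicity breaking [2], underlies most of the mean-field theory of aging. The alternative, a correlation that never vanishes, is called strong ergodicity breaking.

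Simulations of Ising models [3] and numerical solutions of mixed spherical models [4] cast doubt on the generality of the weak scenario. Folena and Zamponi [5] then studied the simplest protocol, gradient descent from a random configuration. Their extrapolations for $(p+s)$-spin models pointed to a nonzero final overlap, although they could not exclude a later crossover.

Integrations up to $t\sim10^6$ have since found memory for initial states equilibrated near the mode-coupling temperature [6,7], and its loss for hotter ones [7]. For a random start, Lang, Citro, Leuzzi and Ricci-Tersenghi [8] constructed asymptotic solutions of the $(p+s)$ models by assuming ultrametricity and local equilibration. All of these solutions forget. The closest rigorous results concern the threshold energy of pure models [9] and the inaccessibility of stable minima [10]. We know of no previous proof that a spherical spin glass remembers a random initial condition.

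In this work we give such a proof, for the protocol of Ref. [5] and for mixtures with a slowly decaying tail of high-order terms. We bound the overlap with the initial condition using a random walk that runs backwards along the trajectory. The roughness at each length scale lets this walk skip a fixed fraction of the trajectory. Summed over scales, the skips bring it back to the initial time within a bounded mean duration, however old the system is.

Several ingredients have precedents. Creep and pinning in high-dimensional random potentials were studied by Horner [11]. Tree coordinates for iterative algorithms on random matrices appear in Refs. [12,13]. The response equation at given correlation was analyzed by Guionnet and Mazza [14].

Section II defines the models, Sec. III states and proves the result, and Sec. IV discusses what remains open. Two preparatory lemmas are proved in the Appendices.

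## II. Definitions

### A. Models

The Hamiltonian is a centered Gaussian function on the sphere $\sum_i\sigma_i^2=N$, with
$$\overline{H(\sigma)H(\sigma')}=Nf(\sigma\cdot\sigma'/N),\qquad f(q)=\sum_{p\ge2}a_pq^p,\qquad a_p\ge0 .$$

Let $0<h\le1/2$. We call the mixture **$h$-rough** if there are $p_0\ge4$ and a positive function $b$ on $[p_0,\infty)$ such that $b(P)$ is nonincreasing, $P^hb(P)$ is nondecreasing, and
$$b(p)\le p^2a_p\le2b(p)\quad(p>p_0),\qquad\sum_{j\ge0}\sqrt{b(2^jp_0)}<\infty .\tag{1}$$
The coefficients with $p\le p_0$ are arbitrary. Examples are a tail $a_p=\epsilon\,p^{-2-h}$ of any amplitude $\epsilon>0$, and
$$f(q)=\sum_{p\ge2}\frac{q^p}{p^2(\ln p)^3},\tag{2}$$
which is $h$-rough for every $h$.

### B. Energy landscape

A rough mixture has $f'(1)<\infty$ and $f''(1)=\infty$. The terms of degree $p\approx P$ vary over overlaps $1-q\approx1/P$. Their curvature and energy scales are
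$$k(P)=\sqrt{Pb(P)},\qquad w(P)=k(P)/P .$$
For $Q\ge P\ge p_0$, the assumptions give
$$\Big(\frac QP\Big)^{1/4}\le\frac{k(Q)}{k(P)}\le\Big(\frac QP\Big)^{1/2},\qquad\Big(\frac PQ\Big)^{(1+h)/2}\le\frac{w(Q)}{w(P)}\le\Big(\frac PQ\Big)^{1/2}.\tag{3}$$
The algorithmic energy [15–17], $E_{alg}=-\int_0^1\sqrt{f''(q)}\,dq$, is finite.

### C. Gradient descent dynamics

As in Ref. [5], we take $N\to\infty$ first. Gradient descent from a random configuration is then described by the dynamical mean-field theory (DMFT) equations [1,18]. For $t\ge t'$ they read
$$\begin{aligned}
\partial_tC(t,t')&=-\mu(t)C(t,t')+\int_0^t\Sigma(t,u)C(u,t')\,du+\int_0^{t'}f'(C(t,u))R(t',u)\,du,\\
\partial_tR(t,t')&=-\mu(t)R(t,t')+\int_{t'}^t\Sigma(t,u)R(u,t')\,du,\\
\mu(t)&=U(t)+\int_0^t\Sigma(t,u)C(t,u)\,du,\qquad U(t)=\int_0^tf'(C(t,u))R(t,u)\,du .
\end{aligned}\tag{4}$$
Here $\Sigma=f''(C)R$, the correlation $C$ is symmetric, $C(t,t)=R(t,t)=1$, and the energy is $E=-U$. All our statements concern these equations.

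Because $f''(1)=\infty$, we define the dynamics through a cutoff. We keep the degrees $p\le n$ and call the solution $(C_n,E_n)$. A **limit dynamics** $(C,E)$ is any locally uniform subsequential limit as $n\to\infty$. Long times are taken last. Section III F shows that such limits exist and are not frozen from the start.

We drop the index $n$ inside proofs. A subscript such as $S$, $\le P$ or $>P$ restricts a quantity to those degrees. For example, $\Sigma_S=f_S''(C)R$, where $C$ and $R$ still solve the full equations. We write $X\lesssim Y$ or $X=O(Y)$ for a bound with a purely numerical constant, independent of $f$, $h$, $n$ and all other parameters.

## III. Results

**Theorem.** *There is a numerical constant $h_0>0$ with the following property. For every $h$-rough mixture with $h\le h_0$, there is $B<\infty$ such that, for all large $n$ and all $t\ge0$,*
$$C_n(t,0)\ge\exp\big[-B\,(1+b(n)\,t)\big].\tag{5}$$
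*Set $q_*=e^{-B}>0$. Every limit dynamics satisfies:*

1. *Memory: $C(t,0)\ge q_*$ and $C(t,t')\ge q_*^2$ for all $t,t'$.*
2. *Confinement: $\displaystyle\lim_{t_w\to\infty}\ \inf_{t\ge0}\ \max_{t'\le t_w}C(t,t')=1$.*
3. *Energy gap: $E(t)\ge E_{alg}+\frac12\int_0^{q_*^2}\sqrt{f''(q)}\,dq$ for all $t$.*

We have not evaluated $h_0$, and the value given by the proof is small. The explicit model (2) is covered whatever that value is.

### A. Gradient descent on trees

We first rewrite Eqs. (4) as a deterministic gradient flow. Let $\mathcal H$ be the space of square-summable real sequences indexed by finite ordered rooted trees. Let $x_\bullet$ be the basis vector of the one-vertex tree.

Define $\eta_p(x)\in\mathcal H$ as follows. On the tree whose root carries the subtrees $\tau_1,\dots,\tau_{p-1}$, its coordinate is $\sqrt{pa_p}\,x_{\tau_1}\cdots x_{\tau_{p-1}}$. Its other coordinates vanish. For a set $S$ of degrees, put
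$$\eta_S=\sum_{p\in S}\eta_p,\qquad U_S(x)=\langle x,\eta_S(x)\rangle,\qquad\mu_S=\sum_{p\in S}pU_p,\qquad\Phi_S=\nabla U_S-\mu_Sx .$$
Then $\langle\eta_S(x),\eta(x')\rangle=f_S'(\langle x,x'\rangle)$, and $\Phi_S$ is the gradient of $U_S$ on the unit sphere.

**Lemma 1.** *Let $\dot x=\Phi(x)$ and $x(0)=x_\bullet$. Then $x(t)$ is a unit vector with nonnegative coordinates. The unique solution of Eqs. (4) has $C(t,t')=\langle x(t),x(t')\rangle$, $R\ge0$ and $C(t,0)=R(t,0)$. Along the flow, $\dot U=\|\dot x\|^2$ and*
$$U_S=\int_0^tf_S'(C(t,u))R(t,u)\,du,\qquad\nabla U_S=\eta_S+\int_0^t\Sigma_S(t,u)\,x(u)\,du .\tag{6}$$

**Lemma 2.** *Let $P_0=4p_0$. There is $P_1\ge2P_0$, independent of $n$, such that for $P\ge P_1$ and at all times,*
$$U_{>P}+\int_0^t\Sigma_{>P}(t,u)\,[1-C(t,u)]\,du\lesssim w(P),\tag{7}$$
$$\mu_{\le P}+U_{>P_0}+\int_0^t\Sigma_{(P_0,P]}(t,u)\,du\lesssim k(P).\tag{8}$$
*For all unit vectors $x,x'$ and all $Q\ge p_0$,*
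$$U_{\le P}(x')-U_{\le P}(x)=\langle\Phi_{\le P}(x),x'-x\rangle+O\big(k(P)\|x'-x\|^2\big),\tag{9}$$
$$|U_{>Q}(x)|+\|\Phi_{>Q}(x)\|\lesssim\sum_{j\ge0}\sqrt{b(2^jQ)},\tag{10}$$
$$U(x)\le\int_0^1\sqrt{f''}-\frac12\int_0^{\langle x,x_\bullet\rangle^2}\sqrt{f''}.\tag{11}$$

The proofs are in Appendices A and B.

### B. How is memory carried?

For $P\ge P_0$, define the **$P$-walk** $u_s$, a Markov process on physical times started at $u_0=t$:

- it decreases at unit speed;
- it jumps from $u$ to $du'$, with $u'<u$, at rate $\Sigma_{>P}(u,u')\,du'$;
- it stops at the moment $s=\zeta$ when it reaches $0$.

At finite $n$ the jump rates are bounded on $[0,t]$. We write $\mathbb E_t$ for the expectation.

Let $m_P(t)=\mu(t)-\int_0^t\Sigma_{>P}(t,u)\,du$. By Eq. (6),
$$m_P=\mu_{\le P}+\alpha_P,\qquad\alpha_P=U_{>P}-\int_0^t\Sigma_{>P}\,(1-C)\,du .\tag{12}$$
Hence, by Eqs. (7) and (8), both $m_P\lesssim k(P)$ and $m_{P_0}\lesssim k(P)$ whenever $P\ge P_1$. Only these upper bounds will be needed.

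Iterating the response equation writes $R$ as a series in $\Sigma$, with factors $e^{-\int\mu}$ between consecutive $\Sigma$'s. All terms are nonnegative, so replacing $\Sigma$ by $\Sigma_{>P}$ lowers the sum. Each factor $e^{-\int\mu}$ equals $e^{-\int m_P}$ times the probability that the walk does not jump on that interval. The term of order $j$ is therefore an expectation over walks with $j$ jumps. For every $\varphi\ge0$ this gives
$$R(t,0)\ge\mathbb E_t\,e^{-\int_0^\zeta m_P(u_s)ds},\qquad\int_0^tR(t,u)\varphi(u)\,du\ge\mathbb E_t\int_0^\zeta e^{-\int_0^sm_P(u_r)dr}\varphi(u_s)\,ds .\tag{13}$$

Since $C(t,0)=R(t,0)$, a bound on the mean duration of the $P_0$-walk implies memory. We measure its progress with the increasing function
$$V(t)=U(t)+\lambda t,$$
where $\lambda>0$ will be chosen in Sec. III E.

### C. How far can the walk move?

The next lemma says that, over short durations, the walk cannot move far in configuration space without changing its energy.

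**Lemma 3.** *Let $P_1\le P\le n$, $0<y\le1$ and $\theta=y/k(P)$. Run the $P_0$-walk from any $t$. Let $\sigma$ be the smallest of $\theta$, $\zeta$, and the first $s$ with $V(u_s)\le V(t)-3w(P)$. Then*
$$\mathbb P_t\big[C(t,u_s)<1-1/P\ \text{ for some }s\le\sigma\big]\lesssim y .$$

*Proof.* Write $k=k(P)$ and $w=w(P)$. By Eq. (8), a jump due to the degrees in $(P_0,P]$ occurs before $\theta$ with probability $O(y)$. It therefore suffices to prove the claim for the $P$-walk. Its generator is
$$\mathcal L\varphi(u)=-\varphi'(u)+\int_0^u\Sigma_{>P}(u,u')[\varphi(u')-\varphi(u)]\,du' .$$
By Eq. (7), its jumps satisfy
$$\int_0^u\Sigma_{>P}(u,u')\|x(u')-x(u)\|^2du'\lesssim w .\tag{14}$$
Equations (6) and (12) give
$$\mathcal Lx=-\Phi_{\le P}-\eta_{>P}+\alpha_Px,\qquad|\alpha_P|\lesssim w .\tag{15}$$
We bound the two forces in turn.

*The coarse force.* By Eqs. (9) and (14), $\mathcal LU_{\le P}=\langle\Phi_{\le P},\mathcal Lx\rangle+O(kw)$. The vectors $\nabla U_{\le P}$ and $\eta_{>P}$ have nonnegative coordinates, so
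$$-\langle\Phi_{\le P},\eta_{>P}\rangle\le\mu_{\le P}\,U_{>P}\lesssim kw .$$
Since $\Phi_{\le P}\perp x$, it follows that $\mathcal LU_{\le P}\le-\|\Phi_{\le P}\|^2+O(kw)$. Dynkin's formula and $k\theta\le1$ give
$$A:=\mathbb E\int_0^\sigma\|\Phi_{\le P}\|^2ds\le\mathbb E\big[U_{\le P}(t)-U_{\le P}(u_\sigma)\big]+O(w).$$

Just before $\sigma$, the difference in brackets is at most $3w+U_{>P}(u_{\sigma-})\lesssim w$. By Eq. (9), a jump $\Delta x$ at time $\sigma$ adds at most $\|\Phi_{\le P}\|\|\Delta x\|+O(k\|\Delta x\|^2)$, with the force evaluated before the jump. Summing over all jumps up to $\sigma$, Eq. (14) yields
$$\mathbb E\sum\|\Phi_{\le P}\|^2\|\Delta x\|^2\lesssim wA,\qquad k\,\mathbb E\sum\|\Delta x\|^2\lesssim w .$$
By Cauchy–Schwarz, $A\lesssim w+\sqrt{wA}$. As $A$ is finite, $A\lesssim w$. Therefore
$$\mathbb E\sup_{s\le\sigma}\Big\|\int_0^s\Phi_{\le P}\Big\|^2\le\theta A\lesssim\theta w .$$

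*The fine force.* By positivity of the coordinates, $\|\int_0^s\eta_{>P}\|$ increases with $s$. The Markov property gives
$$\mathbb E\Big\|\int_0^{\theta\wedge\zeta}\eta_{>P}\Big\|^2\le2\theta\sup_u\mathbb E_u\int_0^{\theta\wedge\zeta}f'_{>P}(C(u,u_s))\,ds .$$
For $s\le\theta$, the exponential weight in Eq. (13) is bounded below by a numerical constant. By Eqs. (13), (6) and (7), the right side is thus $\lesssim\theta\sup_uU_{>P}(u)\lesssim\theta w$.

*The displacement.* Write $x(u_s)-x(t)=M_s+\int_0^s\mathcal Lx$, where $M$ is a martingale. Doob's inequality and Eq. (14) give $\mathbb E\sup_{s\le\sigma}\|M_s\|^2\lesssim\theta w$. The last term of Eq. (15) contributes $O(\theta^2w^2)$. Since $\theta w=y/P\le1$,
$$\mathbb E\sup_{s\le\sigma}\|x(u_s)-x(t)\|^2\lesssim y/P .$$
Markov's inequality concludes the proof. ∎

### D. Does the walk skip part of the trajectory?

From now on we use only the $P_0$-walk. Set $\Theta(P)=y^2/k(P)$ and consider the following property.

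> **$\mathcal Q(P)$:** from any starting point, the mean time that $V(u_s)$ spends before $\zeta$ in any window $(v,v+w(P)]$ is at most $\Theta(P)$.

In the notation of Lemma 3, call a run **good** if $\sigma<\theta$ and $C(t,u_s)\ge1-1/P$ for all $s\le\sigma$. Under $\mathcal Q(P)$ we have $\mathbb E\sigma\le3\Theta(P)=3y\theta$, so $\sigma=\theta$ has probability at most $3y$. By Lemma 3, we can fix a numerical $y>0$, once and for all, such that $\mathcal Q(P)$ implies
$$\mathbb P_t[\text{not good}]\le1/32\qquad\text{for all }t .\tag{16}$$

Three adjacent windows trivially take a mean time at most $3\Theta(P)$. The key step is a strict improvement of this bound.

**Lemma 4.** *There is a numerical $\delta\in(0,1/16]$ such that, if $P_1\le P\le n$ and $\mathcal Q(P)$ holds, the mean time spent in any window of width $3w(P)$ is at most $(3-\delta)\Theta(P)$.*

*Proof.* Write $\Theta=\Theta(P)$ and $k=k(P)$. Split the window into equal parts $I_1,I_2,I_3$, from top to bottom. Let $T_i$ be the time spent in $I_i$, and let $G_i(u)=\mathbb E_uT_i\le\Theta$. The Markov property gives $\mathbb E_uT_i^2\le2\Theta^2$.

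Suppose the claim fails for a starting point $t$. Then $G_i(t)>(1-\delta)\Theta$ for each $i$. Let $\pi$ be the probability that the walk jumps directly from $I_1$ to $I_3$. Such a walk never visits $I_2$. The strong Markov property at the entrance to $I_2$ gives $G_2(t)\le(1-\pi)\Theta$, so
$$\pi<\delta .\tag{17}$$

We now bound $\pi$ from below. The jump rate is proportional to the response, which by Eq. (13) dominates the occupation time of the walk itself.

If $C\ge1-1/P$, the degrees in $(P/2,P]$ alone give $f''_{>P_0}(C)\gtrsim k^2$. On a good run started in $I_1$, all the time spent in $I_3$ precedes $\sigma$. Let $V(u)\in I_1$, and let $J(u)$ be the jump rate from $u$ into $I_3$. Apply Eq. (13) to the indicator of $\{u':V(u')\in I_3,\ C(u,u')\ge1-1/P\}$. For a numerical $c>0$, this gives
$$J(u)\ge ck^2\,\mathbb E_u[T_3;\text{good}]\ge ck^2\,[G_3(u)-\Theta/4].$$
The second step uses Eq. (16) and Cauchy–Schwarz.

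Let $\tau$ be the first time at which the walk is below $I_1$ or has stopped, and set $Z=G_3(u_\tau)$. At most one jump from $I_1$ to $I_3$ can occur. Using the Markov property again,
$$\pi=\mathbb E_t\int_0^\zeta\mathbf 1_{V(u_s)\in I_1}J(u_s)\,ds\ge ck^2\big(\mathbb E_t[T_1Z]-\Theta^2/4\big).$$

We have $0\le Z\le\Theta$ and $\mathbb E_tZ=G_3(t)>(1-\delta)\Theta$. Hence $\mathbb E_t(\Theta-Z)^2\le\delta\Theta^2$, and
$$\mathbb E_t[T_1Z]=\Theta G_1(t)-\mathbb E_t[T_1(\Theta-Z)]\ge(1-\delta-\sqrt{2\delta})\,\Theta^2\ge\Theta^2/2 .$$
Thus $\pi\ge ck^2\Theta^2/4=cy^4/4$. This contradicts Eq. (17) if we take $\delta=\min(1/16,\,cy^4/4)$. ∎

### E. Is the initial condition remembered?

We now prove the theorem. Define $h_0$ and $\lambda$ by
$$3^{(1-h_0)/(1+h_0)}=3-\delta,\qquad\lambda=b(n)/y^2 ,$$
and take $n\ge P_1$. The constants $y$ and $\delta$ do not depend on $h$ or $\lambda$, so these definitions are not circular.

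*The finest scale.* Since $\dot U\ge0$, the quantity $V(u_s)$ decreases at rate at least $\lambda$. The time spent in a window of width $w(n)$ is therefore at most $w(n)/\lambda=\Theta(n)$. So $\mathcal Q(n)$ holds.

*From one scale to the next.* Suppose $\mathcal Q(P)$ holds with $P\ge9P_1$. By Eq. (3) and continuity, there is $P'\in[P/9,P)$ with $w(P')=3w(P)$. The same equation gives $P/P'\ge3^{2/(1+h)}$. Therefore
$$\frac{\Theta(P')}{\Theta(P)}=\frac{P}{3P'}\ge3^{(1-h)/(1+h)}\ge3-\delta ,$$
and Lemma 4 yields $\mathcal Q(P')$. By induction, each interval $[P,9P)$ with $P_1\le P\le n$ contains a scale at which $\mathcal Q$ holds.

*Memory.* Take such a scale $P_*\in[P_1,9P_1)$. Covering $(0,V(t)]$ with windows gives
$$\mathbb E_t\zeta\le\Big(1+\frac{V(t)}{w(P_*)}\Big)\frac{y^2}{k(P_*)} .$$
We have $m_{P_0}\lesssim k(P_*)$ and $U\le\|\eta\|\le\sqrt{f'(1)}$. Equation (13) and Jensen's inequality then give
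$$-\ln C_n(t,0)\lesssim1+\frac{\sqrt{f'(1)}+b(n)\,t}{w(9P_1)} .$$
This is Eq. (5). Since $b(n)\to0$, every limit has $C(t,0)\ge q_*$. Positivity of the coordinates gives $C(t,t')\ge C(t,0)\,C(t',0)$, which completes statement 1.

*Confinement.* Fix $P\ge P_1$ and a limit dynamics. Its energy is monotone and bounded, so there is $t_w$ with $E(t_w)-E(\infty)<w(9P)$. Fix $t>t_w$. Since $\lambda\to0$, for large $n$ in the subsequence we have $V(t)-V(t_w)<3w(9P)$.

Choose a scale in $[P,9P)$ at which $\mathcal Q$ holds. By Eq. (16), a good run from $t$ exists at that scale. Its endpoint $t'=u_\sigma$ satisfies $C_n(t,t')\ge1-1/P$. Moreover, either $t'=0$ or $V(t)-V(t')\ge3w(9P)$, and in both cases $t'\le t_w$. Letting $n\to\infty$ gives $\max_{t'\le t_w}C(t,t')\ge1-1/P$. As $P$ is arbitrary, statement 2 follows.

*Energy.* Statement 3 follows from Eq. (11) and statement 1. ∎

### F. How close are these models to the usual ones?

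By Eq. (10), the force $\Phi$ is a fixed polynomial vector field plus a remainder that can be made small uniformly in $n$. It is therefore bounded and equicontinuous on the sphere, uniformly in $n$. Consequently $C_n$ and $\dot E_n=-\|\Phi\|^2$ are bounded and equicontinuous, and limit dynamics exist by the Arzelà–Ascoli theorem. Each of them has $\dot E(0)=-f'(1)<0$.

Now take any polynomial mixture $f_0$, such as a pure model or one of those in Ref. [5]. With $p_0\ge\max(4,\deg f_0)$, set
$$f_\epsilon(q)=f_0(q)+\epsilon\sum_{p>p_0}p^{-2-h_0}q^p .$$
By Eq. (10), the added energy and force are of order $\sqrt\epsilon$, uniformly in $n$. Grönwall's inequality for the two flows in $\mathcal H$ gives a constant $L$, depending only on $f_0$, such that
$$|C^{f_\epsilon}(t,t')-C^{f_0}(t,t')|+|E^{f_\epsilon}(t)-E^{f_0}(t)|\le L\sqrt\epsilon\,e^{Lt}\qquad(t'\le t).\tag{18}$$
The theorem applies to $f_\epsilon$ for every $\epsilon>0$. Every polynomial model is thus matched, to any accuracy and on any finite time window, by a model that never forgets.

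## IV. Conclusions

Our results are the following.

- Strong ergodicity breaking under gradient descent from a random start, suggested numerically by Folena and Zamponi [5], does occur in mixed spherical spin glasses. For the rough mixtures treated here, a late crossover to forgetting is excluded.
- The dynamics is confined. Every configuration it ever reaches is close to one visited before a sufficiently large waiting time.
- Wherever weak ergodicity breaking holds for a polynomial mixture, it is destroyed by a perturbation with arbitrarily small energy and force.
- A formal aging solution need not be selected. The mixture with $f''(q)=(1-q)^{h-1}$ is $h$-rough. The expression $f'''/(2f''^{3/2})$ of Ref. [8] for the inverse effective temperature is then increasing on $[0,1)$. Extended to this mixture, that construction would predict loss of memory and $E\to E_{alg}$. For $h\le h_0$, both predictions fail.

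The proof needs a curvature scale $k(P)$ that grows almost as fast as $\sqrt P$. It does not apply when $f''(1)<\infty$, nor at a fixed cutoff as $t\to\infty$. It therefore neither confirms the conjecture of Ref. [5] nor contradicts the predictions of Ref. [8] for the $(p+s)$ models themselves. We also do not determine whether the rough dynamics keeps moving or halts at a finite time. Two possibilities remain:

a) Memory extends to some smooth mixtures.

b) There is a critical smoothness beyond which a random initial condition is always forgotten.

## Appendix A: The tree representation

We prove Lemma 1. At finite $n$, the field $\Phi$ is Lipschitz on bounded sets, and $\frac d{dt}\|x\|^2=2\mu(1-\|x\|^2)$. The flow therefore exists for all times on the unit sphere, and $\dot U=\|\dot x\|^2$.

The map $\nabla U$ preserves the cone of vectors with nonnegative coordinates. Treat $\mu(t)$ as given and apply Picard iteration, on successive short intervals, to
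$$x(t)=e^{-\int_0^t\mu}x_\bullet+\int_0^te^{-\int_u^t\mu}\,\nabla U(x(u))\,du .$$
This shows that $x(t)$ stays in the cone.

Set $C(t,t')=\langle x(t),x(t')\rangle\in[0,1]$, and let $R$ solve the response equation with this $C$ and $\mu$. Its Picard iterates are nonnegative. They are dominated by the solution with $f''(C)$ replaced by its finite maximum, whose power series has Catalan coefficients and converges at all times. So $R$ exists globally and $R\ge0$. Define
$$\tilde x(t)=R(t,0)\,x_\bullet+\int_0^tR(t,u)\,\eta(x(u))\,du .$$
The response equation gives $\dot{\tilde x}=\eta(x)-\mu\tilde x+\int_0^t\Sigma(t,u)\tilde x(u)\,du$.

Differentiating $\langle\eta_S(x),\eta(x')\rangle=f_S'(\langle x,x'\rangle)$ in $x$ gives $D\eta_S(x)^*\eta(x')=f_S''(\langle x,x'\rangle)\,x'$. Also $D\eta_S(x)^*x_\bullet=0$. Hence
$$D\eta_S(x(t))^*\tilde x(t)=\int_0^t\Sigma_S(t,u)\,x(u)\,du .$$
Since $\nabla U_S=\eta_S+D\eta_S^*\,x$, the difference $d=x-\tilde x$ obeys
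$$\dot d=D\eta(x)^*d-\mu d+\int_0^t\Sigma(t,u)\,d(u)\,du,\qquad d(0)=0 .$$
Grönwall's inequality gives $x=\tilde x$. This proves Eq. (6) and $C(t,0)=R(t,0)$.

Taking the inner product of $\dot x(t)$ with $x(t')$ gives the correlation equation, and $\mu=\langle x,\nabla U\rangle$ gives the equation for $\mu$. Finally, Eqs. (4) integrated from the diagonal form a Volterra system with polynomial nonlinearities. Its continuous solution is unique, again by Grönwall's inequality.

## Appendix B: Estimates at a fixed scale

We prove Lemma 2.

### 1. Energy

The first step is a tree version of the orthogonal-increment calculation behind $E_{alg}$ [13,15,16]. We need it for complex vectors $z$, with $U_S$ extended as a polynomial.

Let $q_j$ be the squared norm of the part of $z$ on trees of height at most $j$, and let $q_{-1}=0$. The part of $\eta_S(z)$ on trees of height exactly $j+1$ has squared norm $f_S'(q_j)-f_S'(q_{j-1})$. Put $A_j=\int_{q_{j-1}}^{q_j}\sqrt{f_S''}$. Since $f_S''$ is nondecreasing,
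$$(q_{j+1}-q_j)\,[f_S'(q_j)-f_S'(q_{j-1})]\le(q_{j+1}-q_j)\sqrt{f_S''(q_j)}\,A_j\le A_{j+1}A_j .$$
Cauchy–Schwarz at each height, followed by $\sqrt{A_jA_{j+1}}\le(A_j+A_{j+1})/2$, gives
$$|U_S(z)|\le\int_0^{\|z\|^2}\sqrt{f_S''}-\frac12\int_0^{q_0}\sqrt{f_S''}.$$
The right side increases with $f_S''$. This proves Eq. (11), also with the untruncated $f$ on its right side.

Let $S\subset(Q,2Q]$ with $Q\ge p_0$. Then $\sum_Sp^2a_p\le4k(Q)^2$. For $\|z\|^2\le1+4/Q$ we obtain
$$|U_S(z)|\le2k(Q)\Big[\int_0^1q^{Q/2-1}dq+\frac4Q\Big(1+\frac4Q\Big)^Q\Big]\lesssim w(Q).\tag{B1}$$

### 2. Derivatives

Let $x,v$ be real orthonormal vectors and set $z(\phi)=x\cos\phi+v\sin\phi$. If $|\mathrm{Im}\,\phi|\le Q^{-1/2}$, then $\|z(\phi)\|^2=\cosh(2\,\mathrm{Im}\,\phi)\le1+4/Q$. For real $\phi$, Cauchy's estimates and Eq. (B1) give
$$|\partial_\phi U_S|\lesssim\sqrt{b(Q)},\qquad|\partial_\phi^2U_S|\lesssim k(Q).$$
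Summing the first bound and Eq. (B1) over dyadic blocks proves Eq. (10).

The degrees $p\le p_0$ contribute to $\mu$ and to $\partial_\phi^2U$ at most a constant independent of $n$. Choose $P_1\ge2P_0$ such that $k(P_1)$ exceeds this constant. By Eq. (3), the dyadic sums are geometric. For $P\ge P_1$ they give
$$U_{>P}\lesssim w(P),\qquad U_{>P_0}\lesssim w(P_0)\le k(P),\qquad\mu_{\le P}\lesssim k(P),\qquad|\partial_\phi^2U_{\le P}|\lesssim k(P).$$

The function $g(\phi)=U_{\le P}(z(\phi))$ is periodic, so $|g'|\lesssim k(P)$ as well. Write $x'=z(\phi)$ with $0\le\phi\le\pi$. Then $\langle\Phi_{\le P}(x),x'-x\rangle=g'(0)\sin\phi$ and $\phi\lesssim\|x'-x\|$. Taylor's formula for $g$ proves Eq. (9).

### 3. Memory kernel

Let $2p_0\le r\le n$. For $0\le C\le1$ we have $f'_{(r/2,r]}(C)\ge b(r)C^r/4$. Equations (6) and (B1) therefore imply
$$\int_0^tR(t,u)\,C(t,u)^r\,du\lesssim\frac{w(r)}{b(r)}=\frac1{k(r)} .$$

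For $P_0<p\le n$, take $r=p/2$. Since $C^{p-2}\le C^{p/2}$ and $(1-C)\,C^{p-2}\le(4/p)\,C^{p/2}$,
$$\int_0^t\Sigma_p\,du\lesssim w(p),\qquad\int_0^t\Sigma_p\,(1-C)\,du\lesssim\frac{w(p)}p .$$
By Eq. (3), $\sum_{P_0<p\le P}w(p)\lesssim k(P)$ and $\sum_{p>P}w(p)/p\lesssim w(P)$. Together with the bounds of the previous subsection, this proves Eqs. (7) and (8).
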